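\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\E{\mathbf E}\def\P{\mathbf P}
\def\hE{\hat{\mathbf E}}\def\hP{\hat{\mathbf P}}
\def\f{\mathbf f}\def\F{\mathbf F}\def\G{\mathbf G}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cL{\mathcal L}
\def\cR{\mathcal R}\def\ind{\mathbf 1}\def\eps{\epsilon}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
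\DeclareMathOperator{\re}{Re}

\title{The Maximum Modulus of the Determinant\\ of a Matrix-Valued Gaussian Analytic Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\F$ be an $N\times N$ matrix whose entries are independent copies of a Gaussian analytic function of one or several variables. We show that the maximum of the centered field $\log|\det\F|^2$ over a compact $d$-dimensional manifold, less
$\sqrt d\log N-\frac{3}{2\sqrt d}\log\log N$,
converges in law to a Gumbel variable shifted by the logarithm of a critical chaos. This is the behaviour that Fyodorov, Hiary and Keating predicted for unitary matrices. Here it holds for every non-degenerate covariance kernel and in every dimension. It applies in particular to the spherical ensemble $zA-B$ and to the power series $A_0+zA_1+\cdots$.

In one variable we also show that the singular points are locally a Ginibre process and that their smooth statistics are asymptotically normal, again for a general kernel. The proofs proceed by revealing the rows of $\F$ one at a time.
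\end{abstract}

\section{Introduction}

\subsection{Introductory remarks}
In his thesis \cite{Kr06}, Krishnapur proposed random matrix-valued analytic functions as a common home for random matrices and random analytic functions. Two examples are exactly solvable. With independent complex Gaussian matrices as coefficients, the singular points of $zA-B$ and of $A_0+zA_1+\cdots$ are determinantal \cite{Kr06,Kr09}. For a general covariance kernel no such description is available. It is then natural to ask how much of the fine behaviour of large random matrices is shared by the whole class.

One of the most delicate tests is the maximum modulus of the determinant, since all length scales contribute to it. We find its limit law for the whole class. The idea is that the rows of the matrix supply a decomposition into scales: {\em when all but $k$ rows have been revealed, the field $\log|\det\F|$ is known down to distances of order $\sqrt{k/N}$.} At one point the rows contribute independent Gamma variables. At two points their correlation is governed by a single quantity, which is almost conserved from one row to the next.

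The paper is organized as follows.
\begin{itemize}
\item The rest of this section contains the definitions, the background and the statements.
\item In Section~\ref{sec:rows} we study the rows at one point, at two points, and near a point.
\item In Section~\ref{sec:zeros} we find the limiting Gaussian field and prove the results on zeros.
\item In Section~\ref{sec:walk} we compute the probability that a given point is high, and in Section~\ref{sec:pairs} we bound the field from above and estimate pairs of high points.
\item In Section~\ref{sec:proof} we prove the limit law for the maximum.
\end{itemize}

\subsection{Basic notions and definitions}
Let $\f$ be a Gaussian analytic function (GAF) on an open set $\Omega\subset\C^p$, that is, a random analytic function whose values are jointly complex Gaussian with mean zero. Let $K(z,w)=\E[\f(z)\overline{\f(w)}]$, and assume that $K(z,z)>0$. Put
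\[
\hat K(z,w)=\frac{K(z,w)}{\sqrt{K(z,z)K(w,w)}},\qquad
g_z(u,u')=\sum_{i,j}u_i\overline{u'_j}\,\partial_i\bar\partial_j\log K(z,z).
\]
Taylor's formula gives, locally uniformly,
\begin{equation}\label{eq:taylor}
\frac{K(w,w')K(z,z)}{K(w,z)K(z,w')}-1=g_z(w-z,w'-z)+O\big((|w-z|+|w'-z|)^3\big).
\end{equation}
The {\bf matrix GAF} $\F$ is the $N\times N$ matrix whose entries are i.i.d.\ copies of $\f$. Write $\hat\F(z)=\F(z)/\sqrt{K(z,z)}$. With $\psi$ the digamma function, the field that we study is
\[
X(z)=\log|\det\F(z)|^2-\E\log|\det\F(z)|^2=\log|\det\hat\F(z)|^2-\sum_{k=1}^N\psi(k).
\]

\begin{definition}
Let $d\ge1$. A set $\Sigma\subset\Omega$ is {\bf admissible of dimension $d$} if it is a finite union of smoothly embedded closed $d$-simplices with disjoint interiors, and for some $c>0$,
\begin{equation}\label{eq:nondeg}
1-|\hat K(z,w)|^2\ge c|z-w|^2\qquad\mbox{for all }z,w\in\Sigma .
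\end{equation}
We write $\vol$ for the volume on $\Sigma$ given by the Riemannian metric $\re g$.
\end{definition}

Condition (\ref{eq:nondeg}) is a non-degeneracy assumption: it excludes perfectly correlated points and directions. For the canonical GAFs of \cite{Kr06} on the plane, the sphere and the disk, every compact smooth submanifold, with or without boundary, is admissible.

Let $h_0=0,h_1,h_2,\ldots$ be continuous centered Gaussian fields on $\Sigma$, with independent increments in $t$ and
\begin{equation}\label{eq:ht}
\E[h_t(z)h_t(w)]=-\log\big(1-(1-e^{-t})|\hat K(z,w)|^2\big).
\end{equation}
They are constructed in Proposition~\ref{prop:clt}. They approximate the log-correlated field with covariance $-\log(1-|\hat K|^2)$. Throughout the paper,
\[
q=\sqrt d,\qquad m_N=q\log N-\frac{3}{2q}\log\log N,\qquad
dZ_t=(qt-h_t)_+\,e^{qh_t-q^2t/2}\,d\vol .
\]
The measures $Z_t$ are the derivative approximations to a critical Gaussian multiplicative chaos, as in \cite{DRSV}.

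\subsection{Background: Results for characteristic polynomials}
Fyodorov, Hiary and Keating \cite{FHK} predicted the limit law for the maximum of the characteristic polynomial of a Haar unitary matrix on the unit circle. The leading term, the $\log\log$ correction, tightness and convergence in law were established in \cite{ABB}, \cite{PZ1}, \cite{CMN} and \cite{PZ2}, respectively. The limit was recently identified in \cite{LNPZ}.

For zeros spread over the plane, Lambert \cite{La} found the leading term for the Ginibre ensemble. He conjectured convergence in law after centering by what is, in our normalization, $m_N$ with $d=2$. The leading term was then obtained for Coulomb gases \cite{LLZ,Pe} and for matrices with i.i.d.\ entries \cite{CL}. See \cite{CFG} for critical chaos in the latter model. Convergence of the maximum in all dimensions is known for Gaussian log-correlated fields \cite{Ma,DRZ}, but $X$ is not Gaussian.

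\subsection{Our results: for all matrix GAFs}
\begin{theorem}\label{thm:main}
Let $\Sigma$ be admissible of dimension $d$. As $t\to\infty$, $Z_t$ converges weakly in probability to a finite measure $Z$ on $\Sigma$. For every $x\in\R$,
\[
\lim_{N\to\infty}\P\Big[\max_{\Sigma}X\le m_N+x\Big]
=\E\exp\Big(-e^{-qx}\int_\Sigma\kappa\,dZ\Big),
\]
and $0<\int\kappa\,dZ<\infty$ almost surely. Here $\kappa(z)\in(0,\infty)$ depends only on the isomorphism class of the real vector space $T_z\Sigma$ equipped with the form $g_z$. In particular, if $d=1$ or $d=2p$, then $\kappa$ is a constant that depends on $d$ alone.
\end{theorem}

Our estimates are made in charts and involve $\hat\F(z)$ only up to a factor of modulus one. Hence the theorem and its proof apply equally to Gaussian holomorphic sections of a line bundle, for instance on the whole Riemann sphere.

\begin{example}
Let $A,B,A_0,A_1,\ldots$ be independent $N\times N$ matrices with i.i.d.\ standard complex Gaussian entries. Note that $\sum_{k\le N}\psi(k)=N\log(N/e)+\frac12+o(1)$.
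\begin{itemize}
\item {\bf The sphere:} The following variable converges in law:
\[
\sup_{z\in\C}\log\frac{|\det(zA-B)|^2}{(1+|z|^2)^N}-N\log\frac Ne-\sqrt2\log N+\frac3{2\sqrt2}\log\log N .
\]
\item {\bf The disk:} Let $0<r<1$ and $M(r)=\max_{|z|=r}|\det(A_0+zA_1+\cdots)|$. Then
\[
\Big(\frac{e(1-r^2)}{N}\Big)^{N/2}\,\frac{(\log N)^{3/4}}{\sqrt N}\,M(r)
\]
converges in law to a positive finite variable.
\item {\bf Projective space:} The theorem applies with $d=2p$ to $\det(A_0+z_1A_1+\cdots+z_pA_p)$.
\end{itemize}
\end{example}

The same tools describe the zeros. Here $m$ is Lebesgue measure.

\begin{theorem}\label{thm:zeros}
Let $p=1$, and let $\mathcal Z$ be the zero set of $\det\F$, with multiplicities.
\begin{enumerate}
\item[(a)] If $g=g_z(1,1)>0$, then $\sqrt{Ng}\,(\mathcal Z-z)$ converges in law to the infinite Ginibre process.
\item[(b)] If $\varphi\in C_c^2$ is real and supported in an admissible set of dimension $2$, then $\sum_{z\in\mathcal Z}\varphi(z)$, less its mean, converges in law to a centered normal variable with variance
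\[
-\frac1{16\pi^2}\iint\Delta\varphi(z)\Delta\varphi(w)\log\big(1-|\hat K(z,w)|^2\big)\,dm(z)\,dm(w).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
In the invariant determinantal cases, (b) is due to Rider and Vir\'ag \cite{RV}. Local limits of determinants as random entire functions were studied by Krishnapur and Vir\'ag \cite{KV}, and for ratios of matrices by Vianna \cite{Vi}. The function $zI-A$ has non-zero mean and is not among those treated here.
\end{remark}

\begin{remark}
Writing one determinant as a product of distances is classical (Bartlett's decomposition, Girko's method of perpendiculars). The scheme of barriers, entropic repulsion and truncated second moments comes from branching processes and Gaussian fields \cite{Br,Ai,BDZ,Ma}. Counting clusters by the reciprocal of their size is a device from \cite{Al}. What is new is the use of the rows as a decomposition of the whole field, together with Lemmas~\ref{lem:mart}, \ref{lem:local} and \ref{lem:pairs}, which replace Gaussian comparison.
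\end{remark}

Below, $N$ is large. Constants $C,c$ may depend on $\f$, on $\Sigma$ and on parameters that have been fixed. They do not depend on $N$ or on points varying in a compact set.

\section{How to study a matrix GAF? One row at a time}\label{sec:rows}

\subsection{One point}
Reveal the rows of $\F$ in the order $N,N-1,\ldots,1$. Let $\cF_k$ be generated by the rows of index greater than $k$, regarded as functions on $\Omega$. Let $E_k(z)\subset\C^N$ be the space of vectors annihilated by these rows at $z$. For fixed $z$ it has dimension $k$ almost surely.

The {\bf pivot} $\xi_k(z)$ is the squared norm of the restriction of row $k$ of $\hat\F(z)$ to $E_k(z)$. It is independent of $\cF_k$ and has the Gamma$(k,1)$ distribution. The product $\xi_{k+1}\cdots\xi_N$ is the Gram determinant of the revealed rows. Put
\[
\eta_k=\log\xi_k-\psi(k),\qquad S_k=\sum_{j>k}\eta_j ,
\]
so that $S_N=0$ and $S_0=X$. Through the Gram determinant, $S_k$ is defined at all points at once, the value $-\infty$ being allowed. For fixed $a\ge0$,
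\begin{equation}\label{eq:mgf}
\E e^{a\eta_k}=\exp\Big(\frac{a^2}{2k}+O(k^{-2})\Big).
\end{equation}
Hence $\E e^{q(X-S_k)}\sim c_q\,k^{d/2}$ as $k\to\infty$, for a constant $c_q>0$.

\subsection{Two points}
Fix $z,w$ with $|\hat K(z,w)|<1$ and condition on $\cF_k$. In orthonormal bases of $E_k(z)$ and $E_k(w)$, the two restrictions of row $k$ are jointly complex Gaussian vectors $u,v\in\C^k$. Each has identity covariance. The matrix $\Theta_k=\E[vu^*\mid\cF_k]$ is $\hat K(w,z)$ times the matrix of inner products of the two bases, so $\|\Theta_k\|<1$. Revealing row $k$ replaces $\Theta_k$ by its compression, from $u^\perp$ to $v^\perp$. Put
\[
\tau_k=\tr\Theta_k^*\Theta_k,\qquad\sigma_k=k-\tau_k,\qquad
\theta_k=\frac{\tau_k}{k\sigma_k},\qquad
\rho_k=\frac{\tau_k}{k}=\frac{k\theta_k}{1+k\theta_k}.
\]
Then $\tau_{k-1}\le\tau_k$, and
\begin{equation}\label{eq:thetaN}
N\theta_N=\frac{|\hat K(z,w)|^2}{1-|\hat K(z,w)|^2}.
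\end{equation}
The first lemma is a form of the classical Laguerre expansion of bivariate Gamma laws.

\begin{lemma}\label{lem:corr}
Given $\cF_k$, the correlation between a square integrable function of $\xi_k(z)$ and one of $\xi_k(w)$ is at most $\rho_k$ in absolute value.
\end{lemma}
\begin{proof}
Write $\Theta=\Theta_k$. We have $\E e^{-s|u|^2-t|v|^2}=\det\big((1+s)(1+t)-st\,\Theta^*\Theta\big)^{-1}$. The Laguerre polynomials $L_j$ of parameter $k-1$ satisfy $\sum_j(\frac s{1+s})^jL_j(\xi)=(1+s)^ke^{-s\xi}$. Therefore
\[
\sum_{i,j}x^iy^j\,\E\big[L_i(|u|^2)L_j(|v|^2)\big]=\det(I-xy\,\Theta^*\Theta)^{-1}=\E e^{xy|\Theta u|^2}.
\]
Thus different degrees are uncorrelated. In degree $j\ge1$ the correlation is
\[
\frac{\E|\Theta u|^{2j}}{\E|u|^{2j}}=\E|\Theta\hat u|^{2j}\le\E|\Theta\hat u|^2=\rho_k,
\]
where $\hat u=u/|u|$. The $L_j$ form an orthogonal basis for the Gamma law, and the lemma follows.
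\end{proof}

The next lemma says, for $a=0$, that $\theta_k$ is almost conserved.

\begin{lemma}\label{lem:mart}
Let $a,b\ge0$ and
$\Psi_k=e^{a(S_k(z)+S_k(w))}\,(k+k^2\theta_k)^{a^2}\,\theta_k^{\,b}$.
There are $k_*$ and $C$, depending only on $a$ and $b$, such that
\[
\big|\E[\Psi_{k-1}\mid\cF_k]-\Psi_k\big|\le Ck^{-3/2}\,\Psi_k\qquad\mbox{for }k>k_*.
\]
\end{lemma}
\begin{proof}
Condition on $\cF_k$, drop the index $k$, and use a prime for the index $k-1$. If $\tau=0$ then $\tau'=0$, and the ratio $\tau'/\tau$ is not needed. Let $\hat u,\hat v$ be the unit vectors along $u,v$. The vector $y=v-\Theta u$ has covariance $I-\Theta\Theta^*$, of trace $\sigma$. Its projection on $v^\perp$ is minus that of $\Theta u$. Hence
\begin{align*}
\tau'-\tau&=-|\Theta\hat u|^2-|\Theta^*\hat v|^2+|\langle\Theta\hat u,\hat v\rangle|^2,\\
\sigma'-\sigma&=-\langle(I-\Theta\Theta^*)\hat v,\hat v\rangle+\frac{|y|^2-|\langle y,\hat v\rangle|^2}{|u|^2}.
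\end{align*}

Fix $r$ and take $k$ large. A non-negative quadratic form in complex Gaussians, divided by its mean, is a convex combination of standard exponentials, so it is bounded in $L^r$. Also $k/|u|^2$ and $k/|v|^2$ are $1+O(k^{-1/2})$ in $L^r$. Thus $\tau'/\tau-1$ and $\sigma'/\sigma-1$ are $O(1/k)$ in $L^r$, and replacing $|u|^2,|v|^2$ by $k$ in the denominators changes their means by $O(k^{-3/2})$. Wick's formula gives $\E|\langle\Theta u,v\rangle|^2=\tau^2+\tau$ and $\E|\langle y,v\rangle|^2=\sigma^2+\sigma$. We get
\[
\E\frac{\tau'}{\tau}=1-\frac{2-\rho}{k}+O(k^{-3/2}),\qquad
\E\frac{\sigma'}{\sigma}=1-\frac{1-\rho}{k}+O(k^{-3/2}).
\]
In an eigenbasis of $\Theta\Theta^*$, the ratio $\sigma'/\sigma$ is at least a convex combination of the variables $1-|\hat v_i|^2$. So $\E(\sigma/\sigma')^r\le(k-1)/(k-1-r)$, and negative powers may be expanded too.

Next, $\eta_k$ is centered and equals $(\xi_k-k)/k+O(1/k)$ in $L^r$, while $\Cov(|u|^2,|v|^2)=\tau$. Hence
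\begin{equation}\label{eq:etacov}
\E[\eta_k(z)\eta_k(w)\mid\cF_k]=\frac{\rho_k}{k}+O(k^{-3/2}).
\end{equation}
So $e^{a(\eta_k(z)+\eta_k(w))}$ is $1+O(k^{-1/2})$ in $L^r$ and has mean $1+a^2(1+\rho)/k+O(k^{-3/2})$. Since $k+k^2\theta=k^2/\sigma$,
\[
\frac{\Psi'}{\Psi}=e^{a(\eta_k(z)+\eta_k(w))}\Big(1-\frac1k\Big)^{2a^2-b}\Big(\frac{\sigma'}{\sigma}\Big)^{-a^2-b}\Big(\frac{\tau'}{\tau}\Big)^{b}.
\]
In the mean of this product the cross terms are $O(k^{-3/2})$. The coefficient of $1/k$ is
\[
a^2(1+\rho)-(2a^2-b)+(a^2+b)(1-\rho)-b(2-\rho)=0.\qedhere
\]
\end{proof}

\subsection{The neighbourhood of a point}
\noindent{\bf Deterministic bounds: } Fix $c>0$ and let $O$ be the ball of radius $c/\sqrt N$ around $z$. By the Cauchy--Binet formula, $e^{S_k(w)}$ is $|\hat K(w,z)|^{2(N-k)}$ times the squared norm of a vector-valued analytic function of $w\in O$. The first factor lies between two positive constants and has gradient at most $C\sqrt N$. The sub-mean value inequality and Cauchy's estimate give
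\begin{equation}\label{eq:submean}
e^{qS_k(z)/2}\le\frac{C}{|O|}\int_Oe^{qS_k/2},\qquad
\big|e^{X(w)/2}-e^{X(z)/2}\big|\le C\sqrt N|w-z|\sup_Oe^{X/2}\quad(w\in O).
\end{equation}

\noindent{\bf Triangular coordinates: } Fix $z$. Gram--Schmidt gives $\hat\F(z)=TV$, with $V$ unitary and $T$ upper triangular with diagonal entries $\sqrt{\xi_k(z)}$. The entries of $T$ above the diagonal are standard complex Gaussians. These entries, the pivots and $V$ are all independent. By Gaussian regression, for $w$ near $z$,
\[
\frac{\sqrt{K(z,z)}}{K(w,z)}\,\F(w)=(T+\G(w))V ,
\]
where $\G$ is independent of $(T,V)$ and has i.i.d.\ entries with covariance given by (\ref{eq:taylor}). We write $\xi=(\xi_k(z))_{k\le N}$. The diagonal blocks of $T$ on the indices at most $k$ and greater than $k$ are denoted by $T_{\le k}$ and $T_{>k}$.

\begin{lemma}\label{lem:grad}
Let $\omega(x)=\int_0^\infty(1+t/x)^{p+1}e^{-t}dt$. Then
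$\E\big[|\nabla S_k(z)|^{2p+2}\mid\xi\big]\le C\prod_{j>k}\omega(\xi_j)$.
\end{lemma}
\begin{proof}
The derivative of $S_k$ at $z$ in a direction $u$ is $2\re\tr\big(T_{>k}^{-1}(\partial_u\G(z))_{>k}\big)$. Given $T$, it is Gaussian with variance at most $C|u|^2t_k$, where $t_k=1+\|T_{>k}^{-1}\|_{HS}^2$. Inverting a triangular block matrix gives
\[
t_{j-1}=t_j+\frac{1+|yT_{>j}^{-1}|^2}{\xi_j},
\]
where $y$ is the Gaussian part of row $j$ of $T$. Given $T_{>j}$, the numerator divided by $t_j$ is a convex combination of $1$ and standard exponentials. By Jensen's inequality, $\E[t_{j-1}^{p+1}\mid T_{>j},\xi]\le t_j^{p+1}\omega(\xi_j)$. Iterate from $t_N=1$.
\end{proof}

Now fix $P$ and take points $w_1,\ldots,w_P$ within $O(N^{-1/2})$ of $z$. Let $\Gamma$ be a non-negative definite matrix with $\Gamma_{ij}=Ng_z(w_i-z,w_j-z)+O(N^{-1/2})$. With $D_i=\det(I+T^{-1}\G(w_i))$, we have
\begin{equation}\label{eq:localX}
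X(w_i)-X(z)=\log|D_i|^2+N\log|\hat K(w_i,z)|^2=\log|D_i|^2-\Gamma_{ii}+o(1).
\end{equation}
We compare $D=(D_i)$ with a model of fixed size $k$. Let $B'_1,\ldots,B'_P$ be independent standard complex Gaussian $k\times k$ matrices, independent of $T$. Let $\cD_k(\xi_1,\ldots,\xi_k;\Gamma)$ be the conditional law, given the pivots, of the vector
\begin{equation}\label{eq:model}
\tilde D_i=\det\Big(I+k^{-1/2}\,T_{\le k}^{-1}\sum_j(\Gamma^{1/2})_{ij}B'_j\Big),\qquad i\le P .
\end{equation}
For $A\ge1$, let $\cR_A$ be the event that $|\xi_j^{-1}-j^{-1}|\le Aj^{-5/4}$ for all $j\le N$.

\begin{lemma}\label{lem:local}
On $\cR_A$ we have $\E[|D_i|^2\mid\xi]\le C_A$. Moreover, given $A$ and $\eps>0$, the following holds when $k$ is large enough and then $N$ is large enough, uniformly in $z$. On an enlarged space there is a vector $\tilde D$ whose law given $\cF_k$ and $\xi$ is $\cD_k(\xi_1,\ldots,\xi_k;\Gamma)$, and
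\[
\P\big[|D-\tilde D|>\eps\mid\xi\big]\le\eps\qquad\mbox{on }\cR_A .
\]
\end{lemma}
\begin{proof}
We condition throughout on a sequence $\xi$ in $\cR_A$.

\smallskip\noindent{\bf Only a corner matters: } The determinant $D_i$ is the sum of the principal minors of $T^{-1}\G(w_i)$. The minor indexed by a set $J$ is linear in each column of $\G(w_i)$ with index in $J$, and involves no other column. Hence the minors are orthogonal in $L^2$, and the one indexed by $J$ has second moment at most
\[
|J|!\,(C/N)^{|J|}\;\E\det\big(T^{-1}(T^{-1})^*\big)_{J\times J}.
\]
To compute the last expectation, follow the Gram matrix of the rows $J\cap[1,l]$ of $T_{\le l}^{-1}$ as $l$ increases. If $l\in J$, its determinant is multiplied by $\xi_l^{-1}$. If $l\notin J$, the Gram matrix is increased by $\xi_l^{-1}yy^*$, where $y$ is Gaussian with the old Gram matrix as covariance. The determinant is then multiplied by $1+|J\cap[1,l]|/\xi_l$ on average. Therefore
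\begin{equation}\label{eq:minor}
\E\det\big(T^{-1}(T^{-1})^*\big)_{J\times J}\le\prod_{j\in J}\Big(\xi_j^{-1}\prod_{l>j}(1+\xi_l^{-1})\Big)\le\prod_{j\in J}\frac{C_AN}{j^2}.
\end{equation}
By the product formula for $\sinh$,
\[
\sum_J|J|!\prod_{j\in J}\frac{C}{j^2}\le\sum_{r\ge0}\frac{r!\,(C\pi^2)^r}{(2r+1)!}<\infty .
\]
This proves the first assertion. It also shows that $D_i$ is close in $L^2$ to the determinant of its upper left $M\times M$ corner when $M$ is large, uniformly in $N$. The same argument applies to (\ref{eq:model}), uniformly in $k$. Fix such an $M$.

\smallskip\noindent{\bf The corner forgets the revealed rows: } Write $\G(w_i)=N^{-1/2}\sum_j(\Gamma_N^{1/2})_{ij}B_j$, with independent standard Gaussian matrices $B_j$ and $\Gamma_N-\Gamma\to0$. Collect the first $M$ columns of all the $B_j$ in an $N\times PM$ matrix $B$, and let $Y=T^{-1}B$. Subscripts on $B$ and $Y$ refer to rows. Back substitution gives
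\[
Y_{\le k}=T_{\le k}^{-1}\big(B_{\le k}-T'Y_{>k}\big),
\]
where $T'$ is the upper right block of $T$.

Condition on $\cF_k$, $V$ and $B_{>k}$. The matrix in parentheses is then independent of $T_{\le k}$, and has i.i.d.\ Gaussian rows with covariance $\Pi_k=I+Y_{>k}^*Y_{>k}$. So it equals $B'\Pi_k^{1/2}$ with $B'$ standard Gaussian. Complete $B'$ by independent columns to matrices $B'_1,\ldots,B'_P$, and define $\tilde D$ by (\ref{eq:model}). It has the required conditional law, and
\[
N^{-1/2}Y_{\le M}=\big(k^{-1/2}T_{\le k}^{-1}B'\big)_{\le M}\,(k\Pi_k/N)^{1/2}.
\]
The first factor on the right is bounded in $L^2$, by (\ref{eq:minor}) with $k$ in place of $N$. The two corners will therefore be close if $k\Pi_k/N$ is close to $I$.

Row $j$ of $Y$ is conditionally Gaussian with covariance $\Pi_j/\xi_j$. Hence, as $k$ decreases, the matrix $\tilde\Pi_k=\Pi_k/\prod_{j>k}(1+\xi_j^{-1})$ is a martingale started at $I$, and
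\[
\E\|\tilde\Pi_{j-1}-\tilde\Pi_j\|_{HS}^2\le C\xi_j^{-2}\,\E\|\tilde\Pi_j\|_{HS}^2 .
\]
Thus $\E\|\tilde\Pi_k-I\|_{HS}^2\le C/k$, where $C$ depends on $A$ and $PM$. Finally, $\prod_{j>k}(1+\xi_j^{-1})=(N/k)(1+O(k^{-1/4}))$ on $\cR_A$.
\end{proof}

\section{The limiting field and the zeros}\label{sec:zeros}

\begin{proposition}\label{prop:clt}
Let $\Sigma$ be admissible, and let $k(t)/N\to e^{-t}$ for $t=1,\ldots,t_0$. Then $(S_{k(t)})_{t\le t_0}$ converges in law, in the uniform topology on $\Sigma$, to Gaussian fields $(h_t)_{t\le t_0}$ with independent increments and covariance (\ref{eq:ht}).
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:grad}, $\E|\nabla S_k|^{2p+2}\le C(N/k)^{p+1}$ near $\Sigma$ for large $k$. Also $\E S_{k(t)}^2\to t$. Morrey's inequality gives tightness.

For $z\ne w$, Lemma~\ref{lem:mart} with $a=0$ and $b=1,2$ gives $\E(\theta_k-\theta_N)^2\le Ck^{-1/2}\theta_N^2$. By (\ref{eq:etacov}) and (\ref{eq:thetaN}), in probability,
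\[
\sum_{k>k(t)}\E[\eta_k(z)\eta_k(w)\mid\cF_k]=\sum_{k>k(t)}\frac{\theta_N}{1+k\theta_N}+o(1)
\longrightarrow-\log\big(1-(1-e^{-t})|\hat K(z,w)|^2\big).
\]
For $z=w$ the limit is $t$. Since $\sum_{k>k(t)}\E\eta_k^4\to0$, the martingale central limit theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
(a) The rescaled zeros are those of the analytic function $u\mapsto\det\big(I+T^{-1}\G(z+u/\sqrt{Ng})\big)$, which equals $1$ at $0$. As $A\to\infty$, $\P[\cR_A]\to1$ uniformly in $N$. The first part of Lemma~\ref{lem:local} therefore shows that these functions are tight. The second part shows that their finite dimensional laws are approximated by those of (\ref{eq:model}) with $\Gamma_{ij}=u_i\bar u_j$. Hence they converge to a limit that depends on neither $\f$ nor $z$. By Hurwitz's theorem, so do their zeros.

To identify the limit, take $\F=zA-B$ at the origin. Its singular points are determinantal with kernel $\frac N\pi(1+z\bar w)^{N-1}$ with respect to $(1+|z|^2)^{-N-1}dm(z)$ \cite{Kr06,Kr09}. After scaling, this converges to the Ginibre kernel.

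(b) The centered statistic is $\frac1{4\pi}\int X\Delta\varphi\,dm$. Lemma~\ref{lem:mart} and the monotonicity of $\tau_j$ give $\E\rho_j\le Cj\theta_N$ for all $j$. By Lemma~\ref{lem:corr}, the covariance of $X-S_k$ at $z$ and $w$ is at most $C\sum_{j\le k}\min(1/j,\theta_N)$ in absolute value. For $k=\lfloor e^{-t}N\rfloor$ this is at most $C\log(1+e^{-t}|z-w|^{-2})$. So $\int(X-S_k)\Delta\varphi\,dm\to0$ in $L^2$ as $t\to\infty$, uniformly in $N$. Now use Proposition~\ref{prop:clt}.
\end{proof}

\section{The walk attached to a point}\label{sec:walk}

\subsection{Levels and a change of measure}
Fix $x\in\R$, and call $z$ {\bf high} if $X(z)>m_N+x$. Put
\[
n=\lceil\log N\rceil,\quad v=\frac{\log N}{n},\quad\alpha=\frac{m_N+x}{n},\quad
k_0=0,\quad k_s=\lfloor e^{vs}\rfloor\ \ (1\le s\le n).
\]
Then $k_s\asymp e^s$ for $s\ge1$, and $\alpha\to q$. For fixed $s\ge1$ and $t$, we have $k_s=\lfloor e^s\rfloor$ for large $N$ and $k_{n-t}/N\to e^{-t}$. For a level $s\in\{0,\ldots,n\}$ define
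\[
\cG_s=\cF_{k_s},\qquad U_s(z)=\alpha(n-s)-S_{k_s}(z),\qquad\ell(s)=\min(s,n-s)^{1/10}.
\]
The walk $U$ runs from $U_n=0$ down to level $0$, and $z$ is high exactly when $U_0<0$.

Fix $z$ and let $d\hP=e^{qX(z)}d\P/\E e^{qX(z)}$. Under $\hP$ the pivot $\xi_k(z)$ is independent of $\cF_k$ and has the Gamma$(k+q,1)$ law. Conditional laws given all the pivots at $z$ are unchanged. By convexity, $n^{t/n}\le1+t$ for $0\le t\le n$, and hence $e^{-q\alpha t}\le Ce^{-dt}(1+t)^{3/2}$. With (\ref{eq:mgf}) this gives, for $s\le s'$ and $\cG_s$-measurable $\Lambda\ge0$,
\begin{equation}\label{eq:tilt}
\E[\Lambda\mid\cG_{s'}]\le Ce^{-d(s'-s)/2}(1+s'-s)^{3/2}\,\hE\big[\Lambda e^{q(U_s-U_{s'})}\mid\cG_{s'}\big].
\end{equation}

Under $\hP$, step number $s$, namely $U_{s-1}-U_s$, has bounded moments of each order. Its mean is $\alpha-qv+O(e^{-s})$ and its variance is $v+O(e^{-s})$. The logarithm of a Gamma$(a,1)$ variable has Fisher information $a$. By Stam's inequality the step has Fisher information at most $1/v+O(e^{-s})$. The Gaussian logarithmic Sobolev inequality and Pinsker's inequality now show that
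\begin{equation}\label{eq:tv}
\mbox{step $s$ is within $Ce^{-s/2}$ of $N(\alpha-qv,v)$ in total variation.}
\end{equation}

\subsection{Ballot estimates}
For $s\le s'$ and $y\ge1$, let $\cB(s,s',y)$ be the event that $|U_s-U_{s'}|\le y$ and
\[
U_r-U_{s'}\ge-y-\min(r-s,s'-r)^{1/10}\qquad\mbox{for all }s\le r\le s'.
\]

\begin{lemma}\label{lem:ballot}
\begin{enumerate}
\item[(a)] If $s\le r\le s'$, $\Lambda\ge0$ and $\hE[\Lambda^2\mid\cG_r]\le1$, then
\[
\hE[\Lambda;\cB(s,s',y)]\le C(y+r-s)^C(1+s'-s)^{-3/2}.
\]
\item[(b)] Let $\Lambda_r\ge0$ be $\cG_{r-1}$-measurable, with $\hE[(\Lambda_r-1)^2\mid\cG_r]\le C_0e^{-r/4}$ for $s<r\le n$. Then, with $C$ depending on $C_0$,
\[
\hE\Big[\prod_{r>s}\Lambda_r;\cB(s,n,y)\Big]\le Cy^C(1+n-s)^{-3/2}.
\]
\item[(c)] For fixed $y$, as $J\to\infty$, uniformly in $N$,
\[
n^{3/2}\,\hP\big[\cB(0,n,y),\ U_r<\ell(r)\mbox{ for some }J\le r\le n-J\big]\to0 .
\]
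\end{enumerate}
\end{lemma}
\begin{proof}
{\bf Gaussian steps: } Suppose first that the steps have the normal law in (\ref{eq:tv}) and that $\Lambda=1$. Let $t_*=s'-s\ge1$ and $\hat t=\min(t,t_*-t)$. Interpolate $U_{s'-t}-U_{s'}$ by a Brownian motion $W_t$. The condition $|W_{t_*}|\le y$ has probability at most $Cy/\sqrt{t_*}$. Given its endpoint, $W$ is a Brownian bridge.

Let $\phi(t)=6(y^{10}+\hat t)^{1/10}$. Given values at the integers that satisfy $\cB(s,s',y)$, the probability that $W\ge-\phi$ at all times is at least $\prod_{j\ge1}(1-e^{-2j^{1/5}})^2>0$. So we may impose this condition at the cost of a constant factor.

By the Cameron--Martin formula and an integration by parts, the law of $W'=W+\phi$ has density at most $\exp(v^{-1}\int W'd\mu)$ with respect to a bridge with the same endpoints. Here $\mu=-\phi''$ is a positive measure on $(0,t_*)$, and $\int(y+\hat t^{1/2})\,d\mu\le C$. The endpoints lie in $(0,7y]$, so this bridge stays positive with probability at most $Cy^2/t_*$.

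Conditioned to stay positive, the bridge is the norm of a three dimensional Brownian bridge whose endpoints have norm at most $7y$. By Jensen's inequality the density above has bounded second moment under that law. This proves (a) in the present case, with $y^3$ for the polynomial factor. Under the same law, $W'_t\le2\phi(t)$ has probability at most $C\phi(t)^3\hat t^{-3/2}\le Cy^3\hat t^{-6/5}$. By Cauchy--Schwarz,
\begin{equation}\label{eq:repel}
\hP\big[\cB(s,s',y),\ W_t\le\phi(t)\mbox{ for an integer $t$ with }\hat t\ge J\big]\le Cy^5J^{-1/10}t_*^{-3/2}.
\end{equation}

\noindent{\bf Cutting off the last steps: } On $\cB(s,s',y)\cap\{i\le|U_s-U_r|<i+1\}$, the $\cG_r$-measurable event $\cB(r,s',y+i+1+r-s)$ occurs. For $\Lambda$ as in (a) and every $j$, the Cauchy--Schwarz and Markov inequalities give
\[
\hE\big[\Lambda\ind\{|U_s-U_r|\ge i\}\mid\cG_r\big]\le C_j\Big(\frac{1+r-s}{1+i}\Big)^j .
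\]
Also $1+s'-s\le(1+r-s)(1+s'-r)$. Summing over $i$ proves the following implication.
\begin{quote}
If $\cC\in\cG_r$ and $\hP[\cC\cap\cB(r,s',y)]\le Cy^C(1+s'-r)^{-3/2}$ for all $y\ge1$, then the bound in (a) holds for $\Lambda\ind_\cC$.
\end{quote}

\noindent{\bf General steps: } Use (\ref{eq:tv}) to couple each step, independently, with a Gaussian one, and add the extra randomness to the filtration. Split according to the largest $r\in(s,s']$ at which the coupling fails, if there is one. Apply the implication with $\cC$ the event of no failure in $(r,s']$, and $\Lambda=ce^{r/4}\ind\{\mbox{failure at }r\}$. The sum over $r$ converges, and (a) follows for $\Lambda=1$. A second application, with $\cC$ the whole space, gives (a) in general.

For (b), write $\prod_{r>s}\Lambda_r=1+\sum_{r>s}(\Lambda_r-1)\prod_{s<j<r}\Lambda_j$. Term number $r$ has conditional second moment at most $Ce^{-r/4}$ given $\cG_r$, so (a) applies to it.

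For (c), part (a) allows us to discard, first, the event of a failure above a large level $r_0$, and then the event $|U_0-U_{r_0}|>y_0$ for a large $y_0$. What remains is bounded by (\ref{eq:repel}) on $[r_0,n]$, with $y+y_0+r_0$ and $J-r_0$ in place of $y$ and $J$.
\end{proof}

\subsection{The probability of a high point}
Fix a large $\beta$, and define
\begin{align*}
\cA(z)&=\{U_0<0,\ U_s\ge-\beta-\ell(s)\mbox{ for all }s\},\\
\cA_J(z)&=\cA(z)\cap\{U_s\ge\ell(s)\mbox{ for }J\le s\le n-J\}.
\end{align*}
Since $\cA\subset\cB(0,n,\beta)$, Lemma~\ref{lem:ballot} and (\ref{eq:tilt}) give $\P[\cA]\le CN^{-d/2}$. They also show that, uniformly in $N$,
\begin{equation}\label{eq:negl}
N^{d/2}\,\P[\cA\setminus\cA_J]\to0,\qquad
N^{d/2}\,\P[\cA\setminus\cR_A]\to0,\qquad
N^{d/2}\,\P[\cA,\ U_L>y]\to0,
\end{equation}
as $J$, $A$ and $y$ tend to infinity, $L$ being fixed. The first limit is part (c). For the second, apply (a) to the event that a pivot with index in $(k_{r-1},k_r]$ violates $\cR_A$, and sum over $r$. This event has $\hP$-probability at most $Ce^{-r}/A$, by eighth moments for $j>8$ and first moments for $j\le8$. For the third, apply (a) to the event $U_L-U_0>y$.

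We need the exact asymptotics too. Let $\Xi_s=\sum_{j\le e^s}\eta_j-qs$. For a measurable function $\Phi(\xi,y)\in[0,1]$ of the first $\lfloor e^L\rfloor$ pivots and of $y>0$, put
\[
\pi_L(\Phi)=c_q\sqrt{\frac2\pi}\int_0^\beta e^{-qy}\,
\hE\big[\Phi(\xi,y)(\Xi_L-y)_+;\ \Xi_s-y\ge-\beta-s^{1/10}\mbox{ for }1\le s\le L\big]\,dy .
\]
This depends on neither $N$, $z$, $x$ nor $\f$. Put also
\[
\zeta_{N,t}(z)=(U_{n-t})_+\,\exp\big(qS_{k_{n-t}}-q^2t/2\big)\,\ind\{U_{n-i}\ge-\beta-i^{1/10}\mbox{ for }i\le t\}.
\]

\begin{lemma}\label{lem:one}
As $N\to\infty$ and then $L,t\to\infty$, uniformly in $\Phi$ and $z$,
\[
\E\Big|N^{d/2}\,\E\big[\Phi(\xi,-U_0)\ind_\cA\mid\cG_{n-t}\big]-e^{-qx}\pi_L(\Phi)\,\zeta_{N,t}\Big|\to0 .
\]
For large $L$ and $t$, the numbers $\pi_L(1)$ and $\lim_N\E\zeta_{N,t}$ lie between two positive constants, and
\begin{equation}\label{eq:density}
\pi_L(\Phi)\le C\sup_\xi\int\Phi(\xi,y)\,dy .
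\end{equation}
\end{lemma}
\begin{proof}
By (\ref{eq:mgf}) and the definition of $m_N$, the first term equals
\[
(c_q+o(1))\,e^{-qx}\exp\big(qS_{k_{n-t}}-q^2t/2\big)\;n^{3/2}\,\hE\big[\Phi(\xi,-U_0)e^{qU_0}\ind_\cA\mid\cG_{n-t}\big].
\]
The random exponential in front is, up to a factor $1+o(1)$, the density of $\hP$ on $\cG_{n-t}$. So we may alter the integrand on events of $\hP$-probability $o(n^{-3/2})$, in the stated order of limits. We do so twice.

First, replace the steps with index in $(L,n-t]$ by the coupled Gaussian steps. By Lemma~\ref{lem:ballot}(a), which holds for the modified walk as well, the cost is at most $Ce^{-cL}n^{-3/2}$.

Second, interpolate these steps by Brownian motion, and require the path to be positive on $[L,n-t]$. This strengthens the conditions imposed by $\cA$ there. By Lemma~\ref{lem:ballot}(c), we may assume that $U_s\ge\ell(s)$ at the integers in this interval. The path then hits zero with conditional probability at most $\sum_{L\le s<n-t}e^{-2\ell(s)\ell(s+1)}$, which tends to $0$.

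With $t_*=n-t-L$, the transition density of the killed Brownian motion from $u>0$ to $u'>0$ is
\[
\frac{1}{\sqrt{2\pi vt_*}}\exp\Big(-\frac{(u'-u-(\alpha-qv)t_*)^2}{2vt_*}\Big)\big(1-e^{-2uu'/(vt_*)}\big).
\]
Since $(\alpha-qv)t_*=O(\log n)$, this density times $n^{3/2}$ tends to $\sqrt{2/\pi}\,uu'$ and is at most $Cuu'$. Take $u=U_{n-t}$ and $u'=(U_L-U_0)-y$, where $y=-U_0$. For $1\le s\le L$ we have $U_s-U_0=\Xi_s+o(1)$. Dominated convergence proves the first assertion.

A walk with independent centered steps, started at $1$ and set to $0$ for good once it is negative, is a submartingale. So its mean stays at least $1$. For the walks at hand its survival probability tends to $0$. Under $\hP$, $\Xi$ differs from a centered walk by a bounded deterministic sequence, and $(U_{n-i})_{i\le t}$ tends to a standard Gaussian walk. Since $\beta$ is large, the two lower bounds follow. The product of the two numbers is bounded because $\P[\cA]\le CN^{-d/2}$, so each is bounded above.

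The upper bound on $\pi_L(1)$, with $\beta+1$ in place of $\beta$, shows that $\hE[(\Xi_L)_+;\ \Xi_s\ge-\beta-s^{1/10}\mbox{ for }1\le s\le L]$ is bounded. This gives (\ref{eq:density}).
\end{proof}

\section{An upper envelope, and pairs of high points}\label{sec:pairs}
Fix a level $s_*$ so large that $k_{s_*}>4p+4$ and that Lemma~\ref{lem:mart} applies above $k_{s_*}$ for the finitely many exponents used below.

\subsection{The envelope}
Let $r_s=\eps_0e^{(s-n)/2}$, and let $\Sigma_s$ be the closed $2r_s$-neighbourhood of $\Sigma$ in $\C^p$. Here $\eps_0$ is so small that $\Sigma_n\subset\Omega$. Let $\cE_\beta$ be the event that $U_s\ge-\beta-\ell(s)$ everywhere on $\Sigma_s$, for every $s$. On $\cE_\beta$, every high point $z\in\Sigma$ satisfies $\cA(z)$.

\begin{lemma}\label{lem:env}
$\P[\cE_\beta^c]\le Ce^{-\beta/2}$, with $C$ independent of $\beta\ge1$.
\end{lemma}
\begin{proof}
Let $s<n$ be the largest level at which the condition fails, say at $w_0$. Put $b=\beta+\ell(s)$. The ball of radius $r_s$ around $w_0$ lies in $\Sigma_{s+1}$, so the conditions at the larger levels hold throughout it. We claim that
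\begin{equation}\label{eq:morrey}
1\le Cr_s^{-2p}\int_{\Sigma_{s+1}}\Lambda\,e^{-q(U_s+b)/2}\,
\ind\{U_s<C-b,\ U_r\ge-\beta-\ell(r)\mbox{ for }r>s\},
\end{equation}
where $\Lambda=1$ if $s<s_*$, and $\Lambda=1+|r_s\nabla S_{k_s}|^{2p+2}$ otherwise. For $s<s_*$ this is the first inequality in (\ref{eq:submean}): the points with $U_s\ge C-b$ account for at most half of it when $C$ is large. For $s\ge s_*$ it is Morrey's inequality on the ball, applied to the Lipschitz function $\min\{1,(1-b-U_s)_+\}$.

We take the expectation of the integrand at a point $w$, tilting at $w$. For $j>k_{s_*}$, the variable $\omega(\xi_j)$ has $\hP$-mean $1+(p+1)/j+O(j^{-2})$ and variance $O(j^{-3})$. By Lemma~\ref{lem:grad}, for $s\ge s_*$,
\[
\hE[\Lambda\mid\xi]\le1+C\prod_{r>s}\Lambda_r,\qquad
\Lambda_r=\prod_{k_{r-1}<j\le k_r}\frac{\omega(\xi_j)}{\hE\,\omega(\xi_j)}.
\]
These weights satisfy the hypothesis of Lemma~\ref{lem:ballot}(b). If $C-b-U_s\in(i,i+1]$, the event in (\ref{eq:morrey}) is contained in $\cB(s,n,b+i+C')$. By (\ref{eq:tilt}), the expectation of the integrand is at most
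\[
Ce^{-d(n-s)/2}\sum_{i\ge0}(b+i)^Ce^{-qb-qi/2}\le Cr_s^d\,e^{-b/2}.
\]
The set $\Sigma_{s+1}$ has volume at most $Cr_s^{2p-d}$. Hence $\P[\cE_\beta^c]\le C\sum_se^{-(\beta+\ell(s))/2}\le Ce^{-\beta/2}$.
\end{proof}

\subsection{Estimating the second moment}
Fix $\beta$ and $J$. For each $z\in\Sigma$, let $\phi(z)$ be a function of the pivots at $z$ with $0\le\phi(z)\le\ind_{\cA_J(z)}$. Put $M_s(z)=\E[\phi(z)\mid\cG_s]$.

\begin{lemma}\label{lem:pairs}
The following hold for $z,w\in\Sigma$, with $C$ independent of $\phi$, $L$ and $t$.
\begin{enumerate}
\item[(a)] If $z\ne w$ and $\max(L,s_*)\le n-t$, then
\[
\big|\E\Cov\big(M_L(z),M_L(w)\mid\cG_{n-t}\big)\big|\le CN^{-d}e^{-t/2}|z-w|^{-2d-2}.
\]
\item[(b)] Let $s$ be the least level in $[L,n]$ with $e^s\ge N|z-w|^2$, or $s=n$ if there is none. Then
\[
\E[M_L(z)M_L(w)]\le CN^{-d/2}e^{-ds/2}e^{-\ell(s)/3}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
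{\bf One point: } Let $\chi_s$ be the indicator that the conditions in $\cA_J$ hold at all levels $r\ge s$. If $\chi_s=1$ then $U_s\ge\ell(s)-C$. The event $\cA$ implies $\cB(0,s,|U_s|+\beta+\ell(s))$, and the steps below level $s$ are independent of $\cG_s$. Put $a=q-\frac14$. By (\ref{eq:tilt}) and Lemma~\ref{lem:ballot}(a),
\[
M_s\le Ce^{-ds/2}(1+|U_s|)^Ce^{-qU_s}\chi_s\le C\bar M_s,
\qquad\mbox{where }\bar M_s=e^{-ds/2-aU_s}\chi_s .
\]
By (\ref{eq:mgf}), it follows that
\begin{equation}\label{eq:block}
\E[M_r^2\mid\cG_s]\le C\bar M_s^2\qquad\mbox{if }0\le s-r\le s_* .
\end{equation}

\noindent{\bf The covariance, row by row: } Given $\cF_k$, the variable $\E[\phi(z)\mid\cF_{k-1}]$ is a function of $\xi_k(z)$ alone, and likewise at $w$. So Lemma~\ref{lem:corr} applies to the increments of the two martingales. For $k_{s-1}<k\le k_s$, the monotonicity of $\tau_k$ gives $\rho_k\le C\rho_{k_s}$. Summing over these rows, and using Cauchy--Schwarz and (\ref{eq:block}), we get
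\[
\big|\Cov\big(M_{s-1}(z),M_{s-1}(w)\mid\cG_s\big)\big|\le Ck_s\theta_{k_s}\bar M_s(z)\bar M_s(w).
\]
The rows $k\le k_{s_*}$ are treated together as one block, and satisfy the same bound with $s=s_*$.

Now let $s_*\le s\le s'$. We bound $\chi_s$ by $\chi_{s'}$ and apply Lemma~\ref{lem:mart} with $b=1$. This gives
\[
\E\big[k_s\theta_{k_s}\bar M_s(z)\bar M_s(w)\mid\cG_{s'}\big]
\le Ce^{(s'-s)(d-2a\alpha+a^2-1)}\,(1+k_{s'}\theta_{k_{s'}})^{d+1}\bar M_{s'}(z)\bar M_{s'}(w).
\]
The coefficient of $s'-s$ tends to $(q-a)^2-1$, so it is less than $-\frac12$. Summing over levels, for $\max(L,s_*)\le s\le s'$,
\begin{equation}\label{eq:covsum}
\big|\E\big[\Cov(M_L(z),M_L(w)\mid\cG_s)\mid\cG_{s'}\big]\big|
\le Ce^{-(s'-s)/2}(1+k_{s'}\theta_{k_{s'}})^{d+1}\bar M_{s'}(z)\bar M_{s'}(w).
\end{equation}
With $s'=n$ and $s=n-t$, this is (a), by (\ref{eq:thetaN}) and (\ref{eq:nondeg}).

\smallskip\noindent{\bf Proof of (b): } We first claim that
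\begin{equation}\label{eq:reduce}
\E[M_L(z)M_L(w)]\le C\,\E\big[(1+\Lambda)\big(\bar M_s(z)^2+\bar M_s(w)^2\big)\big]
\end{equation}
for a weight $\Lambda$ of the form allowed in Lemma~\ref{lem:ballot}(b). If $s=L$ or $s\le s_*$, this follows from (\ref{eq:block}) with $\Lambda=1$. Otherwise $e^{s-1}<N|z-w|^2$, so $k_s\theta_N\le C$. Then (\ref{eq:covsum}) with $s'=s$ gives (\ref{eq:reduce}) with
\[
\Lambda=\prod_{r>s}\Lambda_r,\qquad\Lambda_r=(\theta_{k_{r-1}}/\theta_{k_r})^{d+1},
\]
where $0/0=1$. By Lemma~\ref{lem:mart}, $\E[\Lambda_r^j\mid\cG_r]=1+O(e^{-r/2})$ for $j\le4$. Hence $\E[(\Lambda_r-1)^4\mid\cG_r]\le Ce^{-r/2}$. The density of the tilt over one step is bounded in $L^2$, so $\hE[(\Lambda_r-1)^2\mid\cG_r]\le Ce^{-r/4}$, for the tilt at either point. This proves the claim.

Finally, $2a-q\ge\frac12$. If $\chi_s=1$ and $U_s\in[i,i+1)$, then $\cB(s,n,|i|+C)$ occurs. By (\ref{eq:tilt}) and Lemma~\ref{lem:ballot},
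\[
\E[(1+\Lambda)\bar M_s^2]\le Ce^{-ds}e^{-d(n-s)/2}\sum_{i\ge\ell(s)-C}(1+|i|)^Ce^{-i/2}
\le CN^{-d/2}e^{-ds/2}e^{-\ell(s)/3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Counting clusters on a grid}
Each simplex of $\Sigma$ is the image of a simplex in $\R^d$ under an embedding $\iota$. Let $H(z)$ be the matrix $\big(g_z(\partial_i\iota,\partial_j\iota)\big)_{i,j\le d}$, so that $\vol$ has density $\sqrt{\det\re H}$ in coordinates. Fix $\delta>0$. The {\bf grid} $\cL$ consists of the points of $\Sigma$ with coordinates in $\delta N^{-1/2}\Z^d$. A {\bf cube} is the image of a closed coordinate cube in the interior of a simplex.

There are at most $CN^{d/2}e^{ds/2}$ pairs of grid points with a given value of $s$ in Lemma~\ref{lem:pairs}(b). So the sum of $\E[M_L(z)M_L(w)]$ over all pairs is bounded. Moreover,
\begin{equation}\label{eq:near}
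\limsup_{N\to\infty}\sum_{\substack{z,w\in\cL\\ R/\sqrt N\le|z-w|\le r}}\E[M_L(z)M_L(w)]\to0
\qquad\mbox{as }r\to0\mbox{ and }\max(L,R)\to\infty .
\end{equation}

Fix $R\ge0$ and a cube $Q$. The {\bf neighbours} of $z\in\cL\cap Q$ are the other grid points of $Q$ within coordinate distance $R/\sqrt N$. Let $n_R(z)$ be one plus the number of high neighbours, and put
\[
\nu(Q)=\sum_{z\in\cL\cap Q}\frac{\ind_{\cA(z)}}{n_R(z)} .
\]
Let $Z_t^\beta$ be the restriction of $Z_t$ to the set where $qi-h_i\ge-\beta-i^{1/10}$ for all $i\le t$.

\begin{proposition}\label{prop:intensity}
There is a random measure $Z^\beta$, with $c\vol\le\E Z^\beta\le C\vol$, such that $\int\varphi\,dZ_t^\beta\to\int\varphi\,dZ^\beta$ in $L^1$ for continuous $\varphi$. There are also numbers $\gamma_{\beta,R}(H)\ge0$, depending only on $H,\beta,R,\delta$, with the following property. As $N\to\infty$ and then $L\to\infty$,
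\[
\E[\nu(Q)\mid\cG_L]\longrightarrow e^{-qx}\int_Q\gamma_{\beta,R}(H(z))\,dZ^\beta(z)
\]
in law, jointly for finitely many cubes. The numbers $\gamma_{\beta,R}(H)$ increase with $\beta$ and decrease with $R$.
\end{proposition}
\begin{proof}
Grid points within $R/\sqrt N$ of the boundary of $Q$ contribute $o(1)$ in $L^1$, and we ignore them.

\smallskip\noindent{\bf The shape of a cluster: } The neighbours $w_i$ of $z$ correspond to the non-zero vectors $u_i\in\delta\Z^d$ with $|u_i|\le R$. We may take $\Gamma_{ij}=u_i^tH(z)u_j$ in Lemma~\ref{lem:local}. With $\tilde D$ distributed as $\cD_{\lfloor e^L\rfloor}(\xi;\Gamma)$, define
\[
\Phi_{L,H}(\xi,y)=\E\Big[\big(1+\#\{i:y+\log|\tilde D_i|^2>\Gamma_{ii}\}\big)^{-1}\Big].
\]
We claim that, as $N\to\infty$ and then $L\to\infty$, uniformly in $z$,
\begin{equation}\label{eq:shape}
N^{d/2}\,\E\Big|\E\Big[\frac{\ind_\cA}{n_R}-\ind_\cA\Phi_{L,H(z)}(\xi,-U_0)\Bigm|\cG_L\Big]\Big|\to0 .
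\end{equation}
Take the coupling of Lemma~\ref{lem:local}, and put $y=-U_0$, which lies in $(0,\beta]$ on $\cA$. By (\ref{eq:localX}), the two counts agree unless one of three things happens:
\begin{enumerate}
\item $\cR_A$ fails;
\item $\cR_A$ holds and $|D-\tilde D|>\eps$;
\item $\big|y+\log|\tilde D_i|^2-\Gamma_{ii}\big|\le C\eps$ for some $i$.
\end{enumerate}
Intersect each with $\cA$. The first has probability at most $\eps N^{-d/2}$ for large $A$, by (\ref{eq:negl}). The second has probability at most $\eps\P[\cA]$, because $\cA$ is determined by the pivots. The conditional probability of the third, given the pivots, is a function $\Phi'(\xi,y)$ with $\int\Phi'dy\le C\eps$. So it contributes at most $(C\eps+o(1))N^{-d/2}$, by Lemma~\ref{lem:one} and (\ref{eq:density}). This proves (\ref{eq:shape}).

\smallskip\noindent{\bf The constant: } By (\ref{eq:shape}) and Lemma~\ref{lem:one}, the number $N^{d/2}\E[\ind_\cA/n_R]$ is uniformly approximated by $e^{-qx}\pi_L(\Phi_{L,H(z)})\E\zeta_{N,t}$. The former does not involve $L$, and $\E\zeta_{N,t}$ is bounded below. Also $\pi_L(\Phi_{L,H})$ is continuous in $H$, by dominated convergence. Hence $\pi_L(\Phi_{L,H(z)})$ is uniformly Cauchy in $L$. Define
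\[
\gamma_{\beta,R}(H)=\frac{\lim_L\pi_L(\Phi_{L,H})}{\delta^d\sqrt{\det\re H}} .
\]
This is continuous in $z\in Q$, and its monotonicity is clear from the definitions of $\pi_L$ and $\Phi_{L,H}$.

\smallskip\noindent{\bf Concentration: } Apply Lemma~\ref{lem:pairs} to $\phi(z)=\ind_{\cA_J(z)}\Phi_{L,H(z)}(\xi,-U_0)$. We have
\[
\E\Big(\sum_zM_L(z)-\sum_zM_{n-t}(z)\Big)^2=\sum_{z,w}\E\Cov\big(M_L(z),M_L(w)\mid\cG_{n-t}\big).
\]
Bound the terms with $|z-w|\le r$ by $\E[M_L(z)M_L(w)]$ and use (\ref{eq:near}) with no lower cut-off. The others contribute at most $Cr^{-2d-2}e^{-t/2}$. So the sum tends to $0$ as $N\to\infty$ and then $L,t\to\infty$.

By (\ref{eq:negl}), replacing $\cA_J$ by $\cA$ costs little in $L^1$ when $J$ is large, uniformly in $L$ and $t$. With (\ref{eq:shape}) and Lemma~\ref{lem:one} we conclude that, in the same order of limits,
\begin{equation}\label{eq:conc}
\E\Big|\E[\nu(Q)\mid\cG_L]-e^{-qx}N^{-d/2}\sum_{z\in\cL\cap Q}\pi_L(\Phi_{L,H(z)})\,\zeta_{N,t}(z)\Big|\to0 .
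\end{equation}

\noindent{\bf The limit: } In (\ref{eq:conc}) we may replace $\pi_L(\Phi_{L,H})$ by its limit in $L$. By Proposition~\ref{prop:clt}, the resulting Riemann sum converges in law to $e^{-qx}\int_Q\gamma_{\beta,R}\,dZ_t^\beta$, jointly for finitely many $t$ and $Q$. The indicators in $\zeta_{N,t}$ cause no trouble, since a given level set of $h_i$ has zero volume almost surely.

Take $R=0$, so that $\Phi_{L,H}=1$. The first term in (\ref{eq:conc}) does not involve $t$. By Fatou's lemma, $\int_Q(\det\re H)^{-1/2}dZ_t^\beta$ is therefore Cauchy in $L^1$, for every cube $Q$. By Lemma~\ref{lem:one}, $c\vol\le\E Z_t^\beta\le C\vol$ for large $t$. Approximation by step functions now gives $L^1$ convergence of the integrals of all bounded measurable functions, and hence the measure $Z^\beta$. The assertion for general $R$ follows from (\ref{eq:conc}).
\end{proof}

\begin{lemma}\label{lem:Z}
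$Z_t$ converges weakly in probability to a finite measure $Z$. Moreover $Z^\beta\uparrow Z$ as $\beta\to\infty$, and $Z(\Sigma)>0$ almost surely.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:env} and Proposition~\ref{prop:clt}, with probability at least $1-Ce^{-\beta/2}$ we have $qt-h_t\ge-\beta-t^{1/10}$ on $\Sigma$ for all $t$. On this event $Z_t=Z_t^\beta$ for all $t$. This proves the convergence statements.

Let $Z_t'=\int e^{qh_t-q^2t/2}d\vol$. On the same event, for any $\lambda>0$,
\[
Z'_t\le\frac{Z_t(\Sigma)}{\lambda}+\int\ind\{-\beta-t^{1/10}\le qt-h_t\le\lambda\}\,e^{qh_t-q^2t/2}\,d\vol .
\]
The last integral has mean at most $C(\lambda+\beta+t^{1/10})/\sqrt t$. Hence $Z_t'\to0$ in probability.

Fix $i$, and replace $h_t$ by $h_t-h_i$ in the definition of $Z_t(\Sigma)$. Since $h_i$ is bounded, the old and the new masses bound each other, up to a finite random factor and an error of order $Z_t'$. Passing to an almost surely convergent subsequence, we see that $\{Z(\Sigma)>0\}$ is a tail event of the independent increments of $h$. Its probability is positive because $\E Z^\beta(\Sigma)>0$, so it is one.
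\end{proof}

\subsection{Distant clusters are conditionally independent}
\begin{lemma}\label{lem:indep}
Fix $L\ge s_*$ and finitely many disjoint cubes $Q_i$. Put $\nu_i=\min\{1,\nu(Q_i)\}$. As $N\to\infty$,
\[
\E\prod_i(1-\nu_i)-\E\prod_i\big(1-\E[\nu_i\mid\cG_L]\big)\to0 .
\]
\end{lemma}
\begin{proof}
Call a grid point a candidate if $U_L\le y$ and $U_s\ge-\beta-\ell(s)$ for all $s\ge L$. By (\ref{eq:negl}), restricting the sums $\nu(Q_i)$ to candidates costs little in $L^1$ when $y$ is large. So we fix $y$ and make this restriction. The set of candidates is $\cG_L$-measurable, and its expected size is bounded, by (\ref{eq:tilt}) and Lemma~\ref{lem:ballot}(a). We may therefore assume that the candidates and their neighbours are bounded in number.

Let $k=k_L$ and condition on $\cG_L$. At each of these points $w$, restrict the first $k$ rows of $\hat\F(w)$ to $E_k(w)$. In orthonormal bases this gives jointly Gaussian $k\times k$ matrices, each of them standard. The variable $\nu_i$ is determined by finitely many comparisons of the variables $U_s(w)-U_L(w)$, for $s<L$ and $w\in Q_i$, with known thresholds. Up to a deterministic shift, each of these variables is an almost everywhere continuous function of one matrix, and has a fixed law without atoms.

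It follows that $\E[\prod_i(1-\nu_i)\mid\cG_L]$ is one of finitely many continuous functions of the joint covariance and of the thresholds in $[-\infty,\infty]$. These parameters range over a compact set, so the continuity is uniform. If the covariances between different cubes are set to zero, the expectation factors.

These covariances are the entries of $\Theta_k(w,w')$, and $\tau_k\le k^2\theta_k$. For points in different cubes, Lemma~\ref{lem:mart} gives $\E\theta_k^{d+1}\le CN^{-d-1}$. There are $O(N^d)$ pairs of grid points. So the largest such covariance tends to $0$ in probability.
\end{proof}

\subsection{The limit law}
\noindent{\bf The maximum on the grid: } Take disjoint cubes $Q_i$ of diameter at most $r$ that cover all of $\Sigma$ except for volume $r$. For large $N$, the expected number of grid points outside the cubes that satisfy $\cA$ is at most $Cr$.

On $\cE_\beta$, we have $\nu(Q_i)=0$ if $Q_i$ contains no high grid point. Otherwise $\nu(Q_i)\ge1$, since $n_R(z)$ is at most the number of such points. Hence
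\begin{equation}\label{eq:none}
\Big|\P\Big[\max_\cL X\le m_N+x\Big]-\E\prod_i(1-\nu_i)\Big|\le\P[\cE_\beta^c]+Cr .
\end{equation}

Let $\nu_i'$ be the part of $\nu(Q_i)$ coming from points $z$ that satisfy $\cA_J$ and have as neighbours all other grid points of $Q_i$ that satisfy $\cA_J$. These points are neighbours of one another, so $\nu_i'\le1$ and hence $\nu_i'\le\nu_i$. With $\phi=\ind_{\cA_J}$ and $p_i=\E[\nu_i'\mid\cG_L]$,
\begin{align*}
\sum_i\E[\nu(Q_i)-\nu_i']&\le\sum_{z}\P[\cA(z)\setminus\cA_J(z)]+\sum_{cR/\sqrt N\le|z-w|\le r}\E[M_0(z)M_0(w)],\\
\sum_i\E p_i^2&\le\sum_{|z-w|\le r}\E[M_L(z)M_L(w)].
\end{align*}
By (\ref{eq:negl}) and (\ref{eq:near}), both are small if we first take $J$ large, and then $r$ small and $R,L$ large. Also $|\prod_i(1-p_i)-e^{-\sum_ip_i}|\le\sum_ip_i^2$.

By Lemma~\ref{lem:indep} we may therefore replace the product in (\ref{eq:none}) by $\exp(-\sum_i\E[\nu(Q_i)\mid\cG_L])$. Now apply Proposition~\ref{prop:intensity}. Let $N\to\infty$, then $L\to\infty$, then $r\to0$ and $R\to\infty$, and lastly $\beta\to\infty$. We obtain
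\begin{equation}\label{eq:grid}
\lim_{N\to\infty}\P\Big[\max_\cL X\le m_N+x\Big]=\E\exp\Big(-e^{-qx}\int_\Sigma\kappa_\delta(H(z))\,dZ(z)\Big),
\end{equation}
where $\kappa_\delta=\lim_\beta\lim_R\gamma_{\beta,R}\in[0,\infty]$.

\smallskip\noindent{\bf The function $\kappa$: } Let $H$ be any non-negative Hermitian $d\times d$ matrix with $\re H>0$. Take the kernel $e^{\langle z,w\rangle}$ on $\C^d$, and a single simplex embedded by a real linear map with Gram matrix $H$. In this example $H(z)\equiv H$. By Lemma~\ref{lem:Z}, the right side of (\ref{eq:grid}) is then a strictly decreasing function of $\kappa_\delta(H)$, which vanishes at infinity. We draw three conclusions.
\begin{itemize}
\item The grids with $\delta=2^{-j}$ are nested. So $\kappa_{2^{-j}}(H)$ increases to a limit $\kappa(H)$.
\item Lemma~\ref{lem:env}, used with $x=0$, gives $\P[\max_\Sigma X>m_N+\beta]\le Ce^{-\beta/2}$. So $\kappa(H)<\infty$.
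\item For large $J$, the number of grid points satisfying $\cA_J$ has mean bounded below, by Lemma~\ref{lem:one} and (\ref{eq:negl}). Its second moment is bounded, by Lemma~\ref{lem:pairs}(b). So it is non-zero with probability bounded below, and $\kappa(H)\ge\kappa_1(H)>0$.
\end{itemize}

\noindent{\bf Removing the grid: } Return to general $\f$ and $\Sigma$. Every point of $\Sigma$ is within $C\delta/\sqrt N$ of the grid. Fix $\eps>0$ and $\beta$. By the second inequality in (\ref{eq:submean}), if $\delta$ is small, then on $\cE_\beta$ the existence of a high point of $\Sigma$ forces $\max_\cL X>m_N+x-\eps$. Thus
\[
\P\Big[\max_\cL X\le m_N+x-\eps\Big]-Ce^{-\beta/2}
\le\P\Big[\max_\Sigma X\le m_N+x\Big]\le\P\Big[\max_\cL X\le m_N+x\Big].
\]
Use (\ref{eq:grid}), and let $\delta=2^{-j}\to0$ by monotone convergence. Then let $\beta\to\infty$ and $\eps\to0$. This proves the limit formula with $\kappa(z)=\kappa(H(z))$. The integral $\int\kappa\,dZ$ is positive by Lemma~\ref{lem:Z}. It is finite because $\P[\max_\Sigma X>m_N+\beta]\le Ce^{-\beta/2}$.

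Finally, reparametrize the simplex in the example above by an invertible real matrix $A$. This replaces $H$ by $A^tHA$, and changes neither $\max_\Sigma X$ nor $Z$. Hence $\kappa(A^tHA)=\kappa(H)$, so $\kappa(z)$ depends only on the isomorphism class of $(T_z\Sigma,g_z)$. There is a single such class when $d=1$, and a single one when $T_z\Sigma=\C^p$. Theorem~\ref{thm:main} is proved.\qed

\end{document}
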